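# THE DIMENSION OF FAMILIES OF CURVES ON GLOBALLY $F$-REGULAR VARIETIES

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that on a globally $F$-regular projective manifold in characteristic $p>0$, for example a Frobenius split Fano manifold, every covering component of the space of rational curves has the expected dimension. There is no restriction on $p$, on the dimension, or on the degree of the curves. Over $\mathbb C$ this follows from generic smoothness. In characteristic $p$ it fails for some Fano manifolds, and the families covered by our theorem need not be separable.

The proof uses a Frobenius splitting to complete the variety to an orbifold with trivial canonical bundle, in the spirit of a device of F. Campana. A count of conditions shows that an oversized family contains a curve with nilpotent Cartier operator. We then prove that such curves cannot cover the orbifold.

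We deduce the geometric form of the Batyrev–Manin upper bound for all geometrically globally $F$-regular manifolds over the function field of a curve. Over a constant field with $Q$ elements, this gives the conjectured bound on rational points up to a loss $O(1/\log Q)$ in the exponent.

**Contents**

1. Introduction.
2. Completion to an orbifold with trivial canonical bundle.
3. Nilpotent polynomials.
4. Nilpotent curves do not cover.
5. The expected dimension.
6. The Batyrev–Manin exponent.
7. Orbifold version, and an inseparable example.

## 1. Introduction.

Let $X$ be a projective manifold of dimension $n\geq1$ over an algebraically closed field $k$, and let $B$ be a smooth connected projective curve of genus $g$. For any $f:B\to X$, deformation theory gives:
$$\dim_{[f]}\mathrm{Hom}(B,X)\geq -K_X.f+n(1-g).$$
Call a family of such maps *covering* if its curves sweep out a dense subset of $X$. When $k=\mathbb C$ and $g=0$, equality holds on every covering component, because its general member is free. This equality underlies Batyrev's heuristic for counting rational points over function fields. The heuristic, however, takes place over a finite field, where generic smoothness is not available. Our concern is the missing upper bound.

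**1.1. Definition.** Let $K=k(B)$, and let $X\subset\mathbb P^\rho_K$ be smooth, projective and geometrically connected, with $L=\mathcal O_X(1)$. The *height* of a point of $X(K)$ is the degree of the corresponding map $B\to\mathbb P^\rho$. For $V\subset X$ open, $M_d(V)$ is the quasi-projective $k$-scheme of points of $V(K)$ of height $d$. We put:
$$\alpha=\alpha(X,L):=\inf\{t : K_X+tL\text{ is pseudo-effective}\}.$$

The upper bound conjectured in [BM 90] has two counterparts in this setting.

**1.2. Conjecture.** (Batyrev–Manin) *For every $\epsilon>0$ there is a dense open $V\subset X$ such that:*

1. *(Geometric form) $\dim M_d(V)\leq(\alpha+\epsilon)d+O(1)$.*
2. *(Arithmetic form) If $X$ is defined over $\mathbb F_Q(B)$, then $V$ has $O(Q^{(\alpha+\epsilon)d})$ points of height at most $d$ over that field.*

For Fano fibrations over $\mathbb C$, the spaces of sections are analysed in [LRT 23]. In characteristic $p$, which we assume from now on, some hypothesis is needed.

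**1.3. Example.** Let $p\geq3$, and let $X$ be the Fermat hypersurface of degree $p+1$ in $\mathbb P^{p+1}$. Then $-K_X=L$, so $\alpha=1$. The lines through a given point of $X$ are cut out in $\mathbb P^p$ by only three equations, and so $X$ is covered by lines. Their covers of degree $d$ depend on more than $2d$ parameters. Thus 1.2 fails for the constant family over $\mathbb P^1$.

The natural hypothesis is the following one, which is also singled out in the discussion of Manin's conjecture in [LT 26].

**1.4. Definition.** A normal projective variety $X$ is *globally $F$-regular* if, for each effective divisor $D$, the map $\mathcal O_X\to F^e_*\mathcal O_X(D)$ splits for some $e>0$.

A Fano manifold is globally $F$-regular as soon as it is Frobenius split: apply [SS 10, Theorem 3.9] to the ample divisor of a splitting. Any complex log Fano variety has globally $F$-regular reduction modulo almost all primes ([SS 10, Theorem 1.2]).

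**1.5. Theorem.** *Let $X$ be a globally $F$-regular projective variety of dimension $n\geq1$, with smooth locus $X_{reg}$. For each $h\geq0$, there is a dense open $V_h\subset X_{reg}$ with the following property. For any pointed curve $(B,b)$ and any $x\in V_h$, the maps $f:B\to X_{reg}$ with $f(b)=x$ and $-K_X.f=h$ form a scheme of dimension at most $h$.*

*Hence any covering component $M$ of $\mathrm{Hom}(B,X_{reg})$, of anticanonical degree $h$, satisfies:*
$$h+n(1-g)\leq\dim M\leq h+n.$$
*In particular, every covering component of $\mathrm{Hom}(\mathbb P^1,X_{reg})$ has the expected dimension.*

For a given complex Fano manifold, it thus suffices to discard one finite set of primes, the same for all degrees.

**1.6. Theorem.** *Let $X$ be as in 1.1, of positive dimension, with $X_{\bar K}$ globally $F$-regular.*

1. *Conjecture 1.2(1) holds for $X$.*
2. *Assume that $X\subset\mathbb P^\rho$ is defined over $\mathbb F_{Q_0}(B)$ by equations of degree at most $\delta$, with $\delta\geq1$. Put $\gamma:=(\rho+1)\log\delta$. For each $\epsilon>0$ there is a dense open $V\subset X$ such that, for every power $Q$ of $Q_0$, the number of points of $V(\mathbb F_Q(B))$ of height at most $d$ is:*
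$$O\big(Q^{(\alpha+\epsilon+\gamma/\log Q)\,d}\big).$$

The second assertion gives 1.2(2) after an extension of the constant field depending on $\epsilon$. We do not obtain 1.2(2) over a fixed constant field.

To our knowledge, such results were available in characteristic $p$ only for particular classes of varieties. Besides the homogeneous and toric ones, these include weak del Pezzo surfaces ([BLRT 23]), cubic hypersurfaces and intersections of two quadrics ([Gl 25], [Ki 26]), and hypersurfaces of dimension exponentially large in their degree ([BS 23]). The passage from dimensions to point counts is that of J. Glas in [Gl 25]. Arbitrary globally $F$-regular varieties were recently shown to be rationally chain connected in [JLR 26b]. That existence theorem is not used here.

Two ideas of [Ca 10] have analogues here. The first (§6 there), whose point of view we follow, is to study a Fano pair by enlarging its boundary until $c_1=0$. The second (§7 there) is to produce curves in special position with respect to a boundary by counting conditions. Campana's obstruction on the completed orbifold comes from pluridifferentials, and these may vanish when pulled back by an inseparable map. We use the Cartier operator and the trace map, which survive inseparability.

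## 2. Completion to an orbifold with trivial canonical bundle.

Let $q=p^e$. We write $\mathcal C$ for the $e$-th iterate of the Cartier operator on rational forms of top degree. If $t_1,\dots,t_n$ is a separating transcendence basis of a function field over $k$, then:
$$\mathcal C\Big(\sum_{I\in[0,q-1]^n}g_I^q\,t^I\,dt\Big)=g_{(q-1,\dots,q-1)}\,dt,\qquad dt:=dt_1\wedge\dots\wedge dt_n.$$
This operator does not depend on the $t_i$, and it preserves regular forms (see [BK 05, §1.3]).

Let $\mathbb T=\mathbb G_m^{r+1}$, with coordinates $y_0,\dots,y_r$. The first coordinate will play a special role. We put:
$$\Lambda:=\{2-q,\,1,\,q\}\times\{-1,0,1\}^r\subset\mathbb Z^{r+1}.$$
Thus $\Lambda$ is finite, and each of its elements has first entry congruent to $1$ modulo $q-1$.

**2.1. Definition.** A *split chart* is a smooth irreducible closed subvariety $U\subset\mathbb T$ of dimension $n\geq1$, equipped with a nowhere vanishing $n$-form $\omega$ such that $\mathcal C(y_0\omega)=c\,\omega$ for some $c\in k^*$.

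**2.2. Lemma.** *Let $X$ be as in 1.5. There exist $q$ and $\sigma\in H^0(X,(1-q)K_X)$ such that:*

1. *$U:=X_{reg}\cap\{\sigma\neq0\}$ has the structure of a split chart.*
2. *Let $\varphi$ map the spectrum of a discrete valuation ring to $X_{reg}$, with generic point in $U$. Put $\mu:=\mathrm{ord}\,\varphi^*\sigma$. Then the vector $(\mathrm{ord}\,\varphi^*y_j)_{0\leq j\leq r}$ is a sum of $\mu$ elements of $\Lambda$.*

**Proof:** Choose a nondegenerate embedding $X\subset\mathbb P^r$ such that $X\cap\{x_0\neq0\}$ is smooth and carries a nowhere vanishing $n$-form $\omega$. Put:
$$D:=\mathrm{div}(x_0\cdots x_r)+|\mathrm{div}\,\omega|,$$
the bars meaning that each coefficient is replaced by its absolute value.

By duality, the maps $F^e_*\mathcal O_X(D)\to\mathcal O_X$ are the maps $g\mapsto\mathcal C(gs\omega)/\omega$, where $\sigma=s\,\omega^{1-q}$ satisfies $\mathrm{div}\,\sigma\geq D$. Choose $e$ and $\sigma$ giving a splitting. Then $\mathcal C(s\omega)=\omega$.

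The set $U$ is the locus where $x_0\cdots x_r\neq0$ and $s\neq0$. The functions $y_0:=s$ and $y_j:=x_j/x_0$, for $j\geq1$, embed it as a closed subvariety of $\mathbb T$. This proves 1.

For 2, let $\nu$ be the order along $\varphi$ of $\omega$, seen as a rational section of $K_X$. Since $\mathrm{div}\,\sigma\geq D$, we have $|\nu|\leq\mu$, and $|\mathrm{ord}\,\varphi^*y_j|\leq\mu$ for $j\geq1$. Moreover $\mathrm{ord}\,\varphi^*y_0=\mu+(q-1)\nu$. The claim follows. $\square$

**2.3. Remark.** The divisor $\Delta^+:=\frac1{q-1}\mathrm{div}\,\sigma$ satisfies $K_X+\Delta^+\sim_{\mathbb Q}0$, and $(X|\Delta^+)$ is the completed orbifold. This reading of a splitting as a boundary is that of [SS 10].

## 3. Nilpotent polynomials.

For $0\neq P\in k[z]$, define an operator $T_P$ on $k(z)$ by $T_P(g)\,dz:=\mathcal C(Pg\,dz)$. On Laurent series:
$$\mathcal C\Big(\sum_jc_jz^jdz\Big)=\sum_ic_{qi+q-1}^{1/q}\,z^idz.\tag{$*$}$$
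The iterates are given by $T_P^l(g)\,dz=\mathcal C^l(P^{e_l}g\,dz)$, where $e_l:=(q^l-1)/(q-1)$.

**3.1. Definition.** The polynomial $P$ is *nilpotent* if each $g\in k[z]$ is killed by some power of $T_P$.

This property is preserved when $P$ is multiplied by a nonzero constant. Since $\mathcal C$ is intrinsic, it is also preserved by invertible affine substitutions in $z$.

**3.2. Lemma.** *Assume that $\deg P\leq(q-1)h$. Then $T_P$ preserves the space $k[z]_{<h}$ of polynomials of degree less than $h$, and each $g\in k[z,1/P]$ is sent into this space by some power of $T_P$.*

*Hence $P$ is nilpotent if and only if $T_P$ is nilpotent on $k[z]_{<h}$. In that case each element of $k[z,1/P]$ is killed by a power of $T_P$.*

**Proof:** The ring $k[z,1/P]$ is preserved by $T_P$. Fix a root of $P$, and let $o(g)$ be $1$ plus the order of $g$ there. By $(*)$, we have $o(T_Pg)\geq(o(g)+1)/q$. So $o$ increases strictly as long as it is nonpositive, and stays positive afterwards. Some iterate of $g$ is thus a polynomial.

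For a polynomial $g$, formula $(*)$ gives:
$$\deg T_Pg+1-h\leq(\deg g+1-h)/q.$$
This implies the remaining assertions. $\square$

**3.3. Example.** A constant polynomial is nilpotent: take $h=0$ in 3.2. On the other hand, $P=R^{q-1}$ is not nilpotent if $R$ is a nonconstant polynomial. Indeed, if $R(\lambda)=0$, then $g=R/(z-\lambda)$ is fixed by $T_P$, because $\mathcal C$ fixes $dz/(z-\lambda)$.

Nilpotence imposes at most $h$ conditions. This is the count familiar from the $p$-rank stratification of moduli of curves (see [FG 04]).

**3.4. Lemma.** *Let $(P_w)_{w\in W}$ be an algebraic family of nonzero polynomials of degree at most $(q-1)h$, with $W$ irreducible. The set of $w$ such that $P_w$ is nilpotent is closed, and each of its components has codimension at most $h$ in $W$.*

**Proof:** Write $P=\sum P_jz^j$, and let $A$ be the matrix $(P_{qi+q-1-j})_{0\leq i,j<h}$. On $k[z]_{<h}=k^h$, we have $T_P(v)=(Av)^{(1/q)}$, the exponent being applied to each entry. This operator is nilpotent exactly when $A$ lies in the closed set:
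$$\mathcal N:=\{A : A^{(q^{h-1})}\cdots A^{(q)}A=0\}.$$

Equivalently, there is a complete flag $(E_i)$ of $k^h$ with $AE_i\subset E_{i-1}^{(q)}$ for all $i$. The pairs consisting of a flag and such a matrix form a vector bundle of rank $h(h-1)/2$ over the flag variety. The flag is determined by $A$ on the nonempty open set where the $(h-1)$-th power of the operator is nonzero. So $\mathcal N$ is irreducible, of dimension $h^2-h$.

Our set is cut out in $W\times\mathcal N$ by $h^2$ equations, whence the bound. $\square$

## 4. Nilpotent curves do not cover.

Let $U\subset\mathbb T$ be a split chart. We describe rational curves on $U$ by the zeros and poles of their coordinates.

**4.1. Definition.** A *type of length $N$* is a sequence $\mathbf m=(m_1,\dots,m_N)\in\Lambda^N$. For $x\in U$ and $a\in\mathbb A^N$, put:
$$P_a(z):=\prod_{i=1}^N(1-a_iz),\qquad f_{x,a}(z):=x\cdot\prod_{i=1}^N(1-a_iz)^{m_i}\in\mathbb T.$$
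Here $\lambda^m:=(\lambda^{m^{(0)}},\dots,\lambda^{m^{(r)}})$ for $m=(m^{(0)},\dots,m^{(r)})\in\mathbb Z^{r+1}$. The map $f_{x,a}$ is defined wherever $P_a\neq0$.

Let $\Sigma_{\mathbf m}\subset U\times\mathbb A^N$ be the set of $(x,a)$ such that $f_{x,a}$ takes its values in $U$. Let $\Sigma^{nil}_{\mathbf m}$ be its subset where $P_a$ is nilpotent. Their fibres over $x$ are written $\Sigma_{\mathbf m,x}$ and $\Sigma^{nil}_{\mathbf m,x}$.

Both sets are closed. For the first, substitute $f_{x,a}$ into the equations of $U$ and expand in powers of $z$. For the second, use 3.4. The fibres are cones containing $0$, since rescaling $a$ amounts to rescaling $z$.

**4.2. Lemma.** $\dim\Sigma_{\mathbf m,x}\leq\lceil N/(q-1)\rceil+\dim\Sigma^{nil}_{\mathbf m,x}$.

**Proof:** Each component of the cone $\Sigma_{\mathbf m,x}$ contains $0$, and $P_0=1$ is nilpotent. Apply 3.4 to that component. $\square$

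The main step is the following. It may be seen as an orbifold relative of the theorem of Patakfalvi and Zdanowicz that weakly ordinary manifolds with trivial canonical bundle are not uniruled ([PZ 20]). Our situation is easier than theirs, because $U$ is affine.

**4.3. Theorem.** *For each type $\mathbf m$, the points $x$ with $\Sigma^{nil}_{\mathbf m,x}\neq\{0\}$ are not dense in $U$.*

**Proof:** Otherwise, some irreducible subvariety $S_0$ of $\Sigma^{nil}_{\mathbf m}\setminus(U\times0)$ dominates $U$. By the congruence satisfied by the elements of $\Lambda$, we can write:
$$y_0\circ f_{x,a}=y_0(x)\,P_a\,G_a^{q-1},\qquad G_a=\prod_i(1-a_iz)^{\nu_i},\quad\nu_i\in\mathbb Z.\tag{$**$}$$

Let $(x,a)\in S_0$. If $f_{x,a}$ were constant, then $P_a=(1/G_a)^{q-1}$ would be the $(q-1)$-th power of a nonconstant polynomial. This contradicts 3.3. So $S_0$ parametrises a covering family of nonconstant curves.

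Choose an irreducible locally closed $S\subset S_0$ of minimal dimension such that the evaluation map $u:S\times\mathbb A^1\dashrightarrow U$ is dominant. We may take $S$ smooth and affine. Then $\dim S=n-1$. Indeed, if $\dim S\geq n$, a general fibre of $u$ has positive dimension. So does its image in $S$, the curves being nonconstant. This image then meets a general hyperplane, and some component of a general hyperplane section of $S$ contradicts minimality.

Thus $u$ is generically finite, though possibly inseparable. It is regular on $Y^\circ:=\{P_a(z)\neq0\}\subset S\times\mathbb A^1$. Extend it to a proper map $u:Y\to U$, with $Y$ normal and containing $Y^\circ$ as a dense open subset. We now need:

**4.4. Lemma.** *Let $u:Y\to U$ be proper, surjective and generically finite, with $Y$ normal. There is an $n$-form $\eta$, regular on $Y_{reg}$, such that $\mathcal C^l\big((y_0\circ u)^{e_l}\eta\big)\neq0$ for all $l\geq0$.*

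**Proof:** Duality provides a nonzero $\mathcal O_U$-linear trace map $\mathrm{Tr}:u_*\omega_Y\to\omega_U$, whether or not $u$ is separable. Traces are compatible with composition, and the trace of Frobenius is the Cartier operator (see [BST 15, §2]). Hence $\mathrm{Tr}$ commutes with $\mathcal C$, and its image is a nonzero $\mathcal C$-stable submodule of $\omega_U$.

We recall why such a submodule is all of $\omega_U$. Take local coordinates $t$ at a closed point, a nonzero germ $\phi\,dt$ in the submodule, and a monomial $t^J$ occurring in $\phi$. If $q^l$ exceeds all entries of $J$, then $\mathcal C^l\big(\phi\prod_it_i^{q^l-1-J_i}dt\big)$ does not vanish at the point.

Since $U$ is affine, there is thus a global section $\eta$ of $\omega_Y$ with $\mathrm{Tr}\,\eta=\omega$. The trace of the form in the statement is $\mathcal C^l(y_0^{e_l}\omega)$. By 2.1, this is a nonzero constant multiple of $\omega$. $\square$

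We return to the proof of 4.3. Let $\kappa:=k(S)$, with separating transcendence basis $t_1,\dots,t_{n-1}$, and let $(x,a)$ be the generic point of $S$. Write $P:=P_a$ and $G:=G_a$. The form given by 4.4 is $\eta=\phi\,dt\wedge dz$, with $\phi\in\kappa[z,1/P]$.

The polynomial $P$ is nilpotent over $\bar\kappa$, and $\phi/G\in\kappa[z,1/P]$. By 3.2, we have $T_P^l(\phi/G)=0$ for some $l$. This means that $P^{e_l}\phi/G$ has no component of index $j=q^l-1$ in the decomposition:
$$\kappa(z)=\bigoplus_{0\leq j<q^l}\kappa(z^{q^l})\,z^j.$$
By $(**)$, we have:
$$(y_0\circ u)^{e_l}\phi=\big(y_0(x)^{e_l}G^{q^l}\big)\cdot\big(P^{e_l}\phi/G\big).$$
The first factor lies in $\kappa(z^{q^l})$. So the product has no component of index $q^l-1$ either.

Now $\kappa(z^{q^l})$ is spanned over $\kappa(z)^{q^l}$ by monomials in $t_1,\dots,t_{n-1}$. The formula of §2 for the Cartier operator therefore gives $\mathcal C^l\big((y_0\circ u)^{e_l}\eta\big)=0$. This contradicts 4.4. $\square$

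**4.5. Definition.** A point $x\in U$ is *$N_0$-general* if $\Sigma^{nil}_{\mathbf m,x}=\{0\}$ for all types $\mathbf m$ of length at most $N_0$.

These types are finite in number. So, by 4.3, the $N_0$-general points contain a dense open subset of $U$. This will suffice for Theorem 1.5.

For Theorem 1.6, one open set must serve for all lengths. We obtain it by breaking a curve at many points simultaneously, in the spirit of [JLR 25].

**4.6. Proposition.** *Let $N_0\geq1$, and let $V\subset U$ be an open set of $N_0$-general points. For any $x\in V$ and any type $\mathbf m$ of length $N$:*
$$\dim\Sigma^{nil}_{\mathbf m,x}\leq(n+1)\lceil N/N_0\rceil.$$

**Proof:** We may assume $N\geq1$. Put $\ell:=\lceil N/N_0\rceil$, and suppose that a component $W$ has dimension at least $(n+1)\ell$.

Fix $a^0\in W$. Since $f_{x,a^0}(0)\in V$, there are distinct $z_1,\dots,z_\ell\in k^*$, not roots of $P_{a^0}$, such that $x_j:=f_{x,a^0}(z_j)\in V$. The set of $a\in W$ with $P_a(z_j)\neq0$ and $f_{x,a}(z_j)=x_j$ for all $j$ is a nonempty fibre of a map to $U^\ell$. It thus has a component $S$ of dimension at least $\ell$.

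After renumbering, $(a_1,\dots,a_\ell):S\to\mathbb A^\ell$ is dominant. So there is a point $a\in S\big(k((\tau))\big)$ such that $a_j\to1/z_j$ as $\tau\to0$, for all $j\leq\ell$.

Put $b_{ij}:=a_i/(1-a_iz_j)$. This Laurent series has a pole if and only if $a_i\to1/z_j$. For each $i$ this happens for at most one $j$, and for each $j$ it happens for at least one $i$. We can thus fix $j$ such that the number of indices $i$ for which $b_{ij}$ has a pole lies between $1$ and $N/\ell\leq N_0$.

Let $t$ be the positive power of $\tau$ such that the $b_i:=t\,b_{ij}$ have finite limits $\bar b_i$, not all zero. At most $N_0$ of these limits are nonzero. From the identity $1-a_i(z_j+tw)=(1-a_iz_j)(1-b_iw)$, we get:
$$f_{x,a}(z_j+tw)=f_{x_j,b}(w),\qquad P_a(z_j+tw)=P_a(z_j)\,P_b(w).$$
So $b$ is a point of the closed set $\Sigma^{nil}_{\mathbf m,x_j}$, and so is its limit $\bar b$. Deleting the zero entries of $\bar b$, and the corresponding $m_i$, shows that $x_j$ is not $N_0$-general. This contradicts $x_j\in V$. $\square$

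## 5. The expected dimension.

We now reduce curves of any genus, in possibly nonconstant families, to the cones of §4, by zooming in at one point of $B$. A related extraction of large families of rational curves from curves of higher genus is made in [JLR 26a].

We consider the following data:

- a dense open $B^\circ\subset B$, and a smooth morphism $\mathcal X\to B^\circ$;
- a section $\sigma$ of $(1-q)K_{\mathcal X/B^\circ}$;
- a closed embedding of $\mathcal U:=\{\sigma\neq0\}$ in $\mathbb T\times B^\circ$, whose closed fibres $\mathcal U_b$ are split charts.

We assume that property 2.2(2) holds on $\mathcal X$.

**5.1. Proposition.** *Let $b\in B^\circ$ and $x\in\mathcal U_b$. Let $M$ be an irreducible algebraic family of pairwise distinct sections $f$ of $\mathcal X\to B^\circ$ with $f(b)=x$. Let $N$ be the number of zeros of $f^*\sigma$ on $B^\circ$, counted with multiplicities, for $f$ generic in $M$. Then $\dim M\leq\dim\Sigma_{\mathbf m,x}$ for some type $\mathbf m$ of length $N$.*

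**Proof:** Regard $f$ as a rational map $B\dashrightarrow\mathbb T$. It has a divisor with coefficients in $\mathbb Z^{r+1}$, and it is determined by this divisor together with the value $f(b)$.

Apply 2.2(2) to the geometric generic member of $M$, and spread out. We get an irreducible variety $S$, quasi-finite and dominant over $M$, maps $p_i:S\to B^\circ\setminus\{b\}$, and a type $\mathbf m$, such that:
$$\mathrm{div}\,f_s=\sum_{i=1}^Nm_i\,[p_i(s)]+E\qquad(s\in S).$$
Here $E$ is a fixed divisor supported on $B\setminus B^\circ$. The map $(p_1,\dots,p_N)$ is therefore quasi-finite. We may assume that $\dim S>0$.

Let $z\in k(B)$ be a uniformiser at $b$. Choose $\zeta\in k(B)$ whose only pole is $b$, of order $\lambda>0$, normalised by $(\zeta z^\lambda)(b)=1$. The closure $Z\subset\mathbb A^N$ of the image of $S$ under $(\zeta\circ p_i)_i$ has dimension $\dim M$. So does the affine cone $Z_\infty$ over its set of points at infinity.

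It is thus sufficient to show that each nonzero $v\in Z_\infty$ equals $(a_1^\lambda,\dots,a_N^\lambda)$ for some $a\in\Sigma_{\mathbf m,x}$.

Choose $s\in S\big(k((\tau))\big)$ whose image in $Z$ tends to the point at infinity given by $v$, and write $p_i$ for $p_i(s)$. After a ramified base change, there is a nonzero $t\in\tau k[[\tau]]$ such that $t^\lambda\zeta(p_i)\to v_i$ for all $i$. If $p_i$ tends to $b$, then $t/z(p_i)$ has a finite limit $a_i$, and $a_i^\lambda=v_i$. Otherwise $v_i=0$, and we put $a_i:=0$.

Let $B'\subset B^\circ$ be an affine neighbourhood of $b$ on which $z$ is regular, étale, and vanishes only at $b$. Consider:
$$\mathcal Y:=\{z=tw\}\subset B'\times\mathbb A^1_w\times\mathrm{Spec}\,k[[\tau]].$$
This is a smooth curve over $k[[\tau]]$, with generic fibre $B'_{k((\tau))}$ and special fibre $\{b\}\times\mathbb A^1_w$. The closure of $p_i$ meets the special fibre if and only if $a_i\neq0$. It then does so transversally, at $w=1/a_i$.

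Each coordinate of $f_s$ is a rational function on $\mathcal Y$. The section $w=0$ misses the horizontal part of its divisor, and its value on this section is a nonzero constant. So its order along the special fibre is zero.

The restriction of $f_s$ to the special fibre thus has divisor $\sum_{a_i\neq0}m_i[1/a_i]$ on $\mathbb A^1_w$, and value $x$ at $0$. It is therefore $f_{x,a}$. It takes its values in $\mathcal U_b$, since $\mathcal U$ is closed in $\mathbb T\times B^\circ$. Hence $a\in\Sigma_{\mathbf m,x}$. $\square$

**Proof (of 1.5):** Take $\sigma$ and $U$ as in 2.2, and put $N:=(q-1)h$. Let $V_h\subset U$ be a dense open set of $N$-general points.

Apply 5.1 to $\mathcal X=X_{reg}\times B$, and to an irreducible family of maps of anticanonical degree $h$ sending $b$ to $x\in V_h$. For each of them, $f^*\sigma$ has exactly $N$ zeros. By 5.1 and 4.2, the family has dimension at most $h+\dim\Sigma^{nil}_{\mathbf m,x}=h$.

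If $M$ is a covering component, there are a general $f\in M$ and a point $b\in B$ with $f(b)\in V_h$. The fibre through $f$ of the evaluation at $b$ has dimension at least $\dim M-n$. Thus $\dim M\leq h+n$. The lower bound is the one recalled in §1. $\square$

Rational curves through general points can therefore be smoothed and lifted as if they were free.

**5.2. Corollary.** *Let $X$ be smooth, projective and globally $F$-regular, and put $V:=V_0\cap\dots\cap V_h$. Let $C$ be a tree of smooth rational curves, and let $f:C\to X$ have anticanonical degree at most $h$ on each component. Assume that $f(C)$ meets $V$, and that all the nodes are mapped into $V$.*

*Then, for any flat projective deformations of $C$ and $X$ over a discrete valuation ring, the relative scheme of morphisms is flat at $[f]$. In particular, $f$ can be smoothed. If $X$ lifts projectively to characteristic zero, so does $f$, after an extension of the base.*

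**Proof:** Near $[f]$, build the map one component at a time. By 1.5, the first component contributes at most its degree plus $n$ parameters. Each further component is attached at a point of $V$, and contributes at most its degree. So $\dim_{[f]}\mathrm{Hom}(C,X)\leq-K_X.f+n=\chi(f^*T_X)$. Equality and flatness follow from [Ko 96, II.1.7]. $\square$

## 6. The Batyrev–Manin exponent.

**Proof (of 1.6):** 1. Let $n:=\dim X$. We first carry out the construction of 2.2 over $K$. The auxiliary embedding, the form $\omega$ and the divisor $D$ can be chosen over $K$.

For suitable $q$, consider the sections $\sigma=s\,\omega^{1-q}$ of $(1-q)K_X-D$ over $\bar K$. For each of them, $\mathcal C(s\omega)=c\,\omega$ with $c\in\bar K$. Those with $c=0$ form a proper subspace, by global $F$-regularity. We can thus choose $\sigma$ defined over $K$ with $c\neq0$.

Spread these data out to a smooth projective $\mathcal X\to B^\circ$. In relative étale coordinates, write $\sigma=\phi\,(dt)^{1-q}$. Then $c^q$ is the Hasse derivative of $\phi$ of order $(q-1,\dots,q-1)$. So $c^q$ is a regular function on $B^\circ$, whose formation commutes with restriction to fibres. After shrinking $B^\circ$, we are therefore in the situation of §5.

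Fix a rational number $\alpha'$ with $\alpha<\alpha'<\alpha+\epsilon$, and then $N_0$ such that:
$$\alpha'\Big(1+\frac{(n+1)(q-1)}{N_0}\Big)\leq\alpha+\epsilon.$$
The sets $\Sigma^{nil}_{\mathbf m}$ of the fibres $\mathcal U_b$ form a closed subset of $\mathcal U\times\mathbb A^N$. Hence the points of $\mathcal U$ which are not $N_0$-general in their fibre form a constructible set. By 4.3, this set is dense in no closed fibre. Its complement thus contains a dense open $\mathcal V\subset\mathcal U$.

Since $K_X+\alpha'L$ is big, it is $\mathbb Q$-linearly equivalent to an effective $\mathbb Q$-divisor. Let $V$ be the generic fibre of $\mathcal V$, with the support of this divisor removed.

Let $f\in V(K)$ have height $d$, and let $N$ be the number of zeros of $f^*\sigma$ on $B^\circ$. Up to a bounded term, $N$ is at most the height of $f$ with respect to $\mathrm{div}\,\sigma\sim(1-q)K_X$. The height attached to an effective divisor is bounded below outside its support. Hence:
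$$N\leq(q-1)\alpha'd+O(1),$$
uniformly on $V(K)$.

Let now $M$ be a component of $M_d(V)$. Choose $f\in M$ and $b\in B^\circ$ with $x:=f(b)\in\mathcal V$. The members of $M$ passing through $x$ contain an irreducible family of dimension at least $\dim M-n$. Applying 5.1, 4.2 and 4.6 to this family, we get:
$$\dim M\leq n+\Big\lceil\frac N{q-1}\Big\rceil+(n+1)\Big\lceil\frac N{N_0}\Big\rceil\leq(\alpha+\epsilon)d+c_0,$$
with $c_0$ independent of $d$ and $M$.

2. Take $V$ as above for $k=\bar{\mathbb F}_{Q_0}$, and replace it by the intersection of its Galois conjugates. A point of height $d$ over $\mathbb F_Q(B)$ is given by a line bundle $A$ of degree $d$ on $B_{\mathbb F_Q}$, together with $\rho+1$ sections of $A$ without common zero. The number of possible $A$ is bounded independently of $d$.

Fix $A$. The tuples of sections form an affine space of dimension at most $(\rho+1)(d+1)$. The equations of $X$ define in it a closed subset, cut out by polynomials of degree at most $\delta$. By Bézout's inequality, the degrees of its components add up to at most $\delta^{(\rho+1)(d+1)}$.

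The tuples without common zero which give a point of $V$ form an open part of this subset, of dimension at most $\dim M_d(V)+1$. We keep only the components which meet this open part.

An irreducible affine variety of dimension $j$ and degree $\theta$ has at most $\theta Q^j$ points with coordinates in $\mathbb F_Q$. So the number of tuples to be counted is at most:
$$\delta^{(\rho+1)(d+1)}\,Q^{(\alpha+\epsilon)d+c_0+1}.$$
Since $\delta^{\rho+1}=Q^{\gamma/\log Q}$, summing over $A$ and over the heights up to $d$ gives the claim. $\square$

## 7. Orbifold version, and an inseparable example.

A pair $(X|\Delta)$, with $\Delta$ an effective $\mathbb Q$-divisor, is globally $F$-regular if 1.4 holds with $D$ replaced by $\lceil(p^e-1)\Delta\rceil+D$.

**7.1. Theorem.** *Let $(X|\Delta)$ be projective and globally $F$-regular. Let $M$ be an irreducible covering subvariety of $\mathrm{Hom}(B,X_{reg})$, with general member $f$. Then:*
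$$\dim M\leq-K_X.f-\deg\lfloor f^*\Delta\rfloor+n.$$

**Proof:** In the proof of 2.2, add $\lceil\Delta\rceil$ to $D$, and choose $\sigma$ with $\mathrm{div}\,\sigma\geq(q-1)\Delta+D$. For $\varphi$ as in 2.2(2), put $j:=\lfloor\mathrm{ord}\,\varphi^*\Delta\rfloor$ and $\mu':=\mu-(q-1)j$. Then:
$$\mu'\geq\mathrm{ord}\,\varphi^*D,\qquad\mathrm{ord}\,\varphi^*y_0=\mu'+(q-1)(\nu+j),\qquad|\nu+j|\leq\mu'.$$
So 2.2(2) holds with $\mu'$ in place of $\mu$.

Shrink $M$ so that $\deg\lfloor f^*\Delta\rfloor$ is constant on it. The proofs of 5.1 and 1.5 now apply with $N=(q-1)\big(-K_X.f-\deg\lfloor f^*\Delta\rfloor\big)$. $\square$

Suppose for instance that $\Delta=\sum(1-\frac1{m_j})D_j$, and that all orders of contact of $f$ with $D_j$ are divisible by $m_j$. The bound is then $-(K_X+\Delta).f+n$. So the $\Delta.f$ conditions counted in [Ca 10, §7] are really independent on covering families of rational curves.

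We finally show that Theorem 1.5 cannot be explained by freeness.

**7.2. Example.** Let $p=3$. Let $X\to\mathbb P^2$ be the bundle of lines in the kernel $\mathcal E$ of $(x^2,y^2,z^3):\mathcal O(-2)^{\oplus2}\oplus\mathcal O(-3)\to\mathcal O$. It is a smooth threefold, with bihomogeneous equation:
$$\Phi:=x^2u+y^2v+z^3w=0.$$
The ring $k[x,y,z,u,v,w]/(\Phi)$ is regular where $z\neq0$. Moreover $z\Phi^2$ contains the term $2x^2y^2zuv$, all of whose exponents are less than $3$. So this ring is strongly $F$-regular, by the criterion of [Gs 96]. A homogeneous coordinate ring of $X$ is a direct summand of it, and $X$ is thus globally $F$-regular.

Over the line $z=\lambda x+\mu y$, with $\lambda\mu\neq0$, consider the section $(u,v,w)=(\lambda^3x,\mu^3y,-1)$. It defines a subbundle $\mathcal O(-3)$ of $\mathcal E$, with quotient $\mathcal O(-4)$. Its anticanonical degree is therefore $3-1=2$.

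These sections cover $X$. With their parametrisations they form a family of dimension $5$, which is dense in a component of $\mathrm{Hom}(\mathbb P^1,X)$, by 1.5. But they all meet the curve $\{x=u=0\}$, whereas a general deformation of a free curve avoids any given subset of codimension two ([Ko 96, II.3.7]). So this covering component contains no free curve.

**7.3. Remark.** It is conjectured in [LT 26] that globally $F$-regular Fano manifolds are separably rationally connected. The present results do not settle this.
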